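\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ev}[1]{\langle\psi|#1|\psi\rangle}

\begin{document}
\title{Parallel Repetition for Entangled XOR Games:\\ No Uniform Bound for Four Players}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Raz's parallel repetition theorem has no analogue for entangled XOR games with four or more players. For every $n$ we construct a four-player XOR game with $\mathrm{poly}(n)$ questions whose entangled bias is at most $1-\eps_0$, for an absolute constant $\eps_0>0$. Nevertheless, classical players achieve bias $1/2-o(1)$ on the XOR of $n$ copies, and entangled players win all $n$ copies with probability $1/4-o(1)$.

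Apart from a public label, the questions in our games are linear forms in a uniformly random group element. For such games four players is the exact threshold: with three players, entangled bias $1-\eps$ implies that the XOR of $n$ copies has entangled bias at most $(1-c\eps)^n$, for an absolute constant $c>0$.

For two players, the entangled bias is exactly multiplicative~\cite{CSUU08}. For more players, Zhao, Wang and Huang~\cite{ZWH26} recently proved exponential decay at a rate that depends on the game. Our results show that this dependence cannot be removed in general.
\end{abstract}

\section{Introduction}
This paper is about the rate at which repetition makes a multi-player game harder for players who share entanglement.

In a $k$-player \emph{XOR game} $G$, a referee draws questions $q=(q_1,\dots,q_k)$ from a known distribution and sends $q_j$ to player $j$. Each player returns one bit, without communicating. The players win if the parity of their bits equals a target $t(q)$. The \emph{bias} of a strategy is its probability of winning minus its probability of losing. We write $\beta(G)$ and $\beta^*(G)$ for the optimal classical and entangled biases.

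There are two standard ways to repeat $G$. In both, the referee draws $n$ independent question tuples, and each player sees all $n$ of their own questions.
\begin{enumerate}
\item In $G^{\oplus n}$, each player returns one bit, and the target is the XOR of the $n$ targets.
\item In $G^n$, each player returns $n$ bits, and all $n$ copies must be won. We write $\omega^*(G^n)$ for the optimal entangled winning probability.
\end{enumerate}

Raz's theorem~\cite{Raz98} says that the value of a repeated two-player game decays exponentially, at a rate that depends only on the original value and the answer length. The rate is independent of the number of questions. This is what makes the theorem useful for proof systems, where the question sets grow with the input. Bounds of this kind are now known for all entangled two-player games~\cite{OAI26}. For two-player XOR games, Cleve, Slofstra, Unger and Upadhyay~\cite{CSUU08} proved the identity $\beta^*(G^{\oplus n})=\beta^*(G)^n$.

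For classical multi-player games, progress began with special cases such as the GHZ game~\cite{HR20,GHMRZ21,BKM23} and XOR games~\cite{BBKLM25,BM26}. Exponential decay has now been proved for every fixed game by Gemini; see Mittal's exposition~\cite{Mit26}.

Palazuelos and Vidick~\cite[Problem 3.2]{PV16} asked whether the entangled bias of three-player XOR games obeys a (perfect) parallel repetition theorem. Zhao, Wang and Huang~\cite{ZWH26} showed that perfect repetition fails. They also showed that $\beta^*(G^{\oplus n})\le r(G)^n$ for some $r(G)<1$ whenever $\beta^*(G)<1$. The same holds for any number of players if the commuting-operator bias is below $1$. Their $r(G)$ depends on the whole game, which leaves open the question in the form that Raz answered:
\begin{quote}
\emph{For $k$-player XOR games, is there a bound on $\beta^*(G^{\oplus n})$, or on $\omega^*(G^n)$, that depends only on $k$, $n$ and $1-\beta^*(G)$ and tends to zero as $n$ grows?}
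\end{quote}

We show that the answer is no for every $k\ge4$. Our examples belong to the following class, which includes the GHZ game and number-on-forehead games with uniform inputs.

\begin{definition}
An XOR game has \emph{linear questions} if it has the following form. The referee draws a label $\lambda$ from some distribution. The label specifies a subgroup $Q_\lambda$ of a product of $k$ finite abelian groups. The referee then draws $q\in Q_\lambda$ uniformly and sends $(\lambda,q_j)$ to player $j$. The target is an arbitrary function of $(\lambda,q)$.
\end{definition}

\begin{theorem}\label{thm:four}
There is an absolute constant $\eps_0>0$ with the following property. For every $m\ge2$ there is a four-player XOR game $G_m$, with linear questions and at most $8^m$ questions per player, such that for $L=(2^m-2)/m$:
\begin{enumerate}
\item $\beta^*(G_m)\le1-\eps_0$.
\item For all $n$, $\ \beta(G_m^{\oplus n})\ge\frac12\bigl(1-\frac{n^2}{2L}\bigr)$ and $\omega^*(G_m^n)\ge\frac14\bigl(1-\frac{n^2}{2L}\bigr)$.
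\item As $n\to\infty$, both $\beta(G_m^{\oplus n})$ and $\omega^*(G_m^n)$ are at least $4^{-(1+o(1))n/L}$.
\end{enumerate}
\end{theorem}

Thus, with $N$ questions, the rate of decay can be $O(N^{-1/3}\log N)$. Adding players who receive only the label changes no bias, so the theorem extends to all $k\ge4$. It also implies that repetition can have almost no effect.

\begin{corollary}\label{cor:flat}
For all $n\ge1$ and $\eta>0$ there is a four-player XOR game $H$ with $\frac13\le\beta^*(H)\le1-\eps_0$ and $\beta^*(H^{\oplus n})\ge\beta^*(H)-\eta$.
\end{corollary}

For three players and linear questions the answer is yes, with the best possible dependence on the gap up to a constant factor.

\begin{theorem}\label{thm:three}
There is an absolute constant $c>0$ such that every three-player XOR game $G$ with linear questions and $\beta^*(G)=1-\eps$ satisfies, for all $n$,
\[\beta^*(G^{\oplus n})\le(1-c\eps)^n\qquad\text{and}\qquad\omega^*(G^n)\le(1-c\eps/2)^n.\]
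\end{theorem}

Together with~\cite{CSUU08}, these theorems answer the question for linear questions and every $k$, and for general XOR games and every $k\ne3$. We do not settle the case of three players with an arbitrary question distribution.

\subsection{Technical Overview}
Let $\F=\F_{2^m}$. In $G_m$ the referee announces a random $\lambda\in\F$ and draws two uniform pairs $(x,y),(u,w)\in\F^2$. Each player is given one of the four forms
\[x,\qquad y,\qquad x+y,\qquad x+\lambda y,\]
evaluated on both pairs. The target is $\Tr(x)\Tr(w)$.

\paragraph{Many Copies Are Easy}
Over $n$ copies, the target is
\[\Bigl(\sum_i\Tr\,x^i\Bigr)\Bigl(\sum_i\Tr\,w^i\Bigr)+\sum_{i\ne i'}\Tr(x^i)\Tr(w^{i'}).\]
The first term is $0$ with probability $3/4$, so it suffices for the players to compute XOR shares of the cross terms. A cross term looks just like the original target, except that its two pairs come with different labels. Sharing it amounts to solving a linear system whose determinant is the difference of the labels. The system is singular for a single copy, but it is solvable for two copies with non-conjugate labels.

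\paragraph{One Copy Is Hard}
The singular system reduces to the equation $K(\lambda a)+\lambda K(a)=\Tr(a)$ for an additive map $K$, and this equation has no solution. We must extract such a $K$ from any nearly perfect entangled strategy, with a loss that does not depend on $m$.

We multiply one player's observables around a rectangle of questions. The resulting unitaries are approximately bilinear in the sides of the rectangle. Moreover, each of them can be reproduced on the shared state by two other players separately. We show that all such unitaries are simultaneously predicted by a single classical measurement. The proof broadcasts the player's system down a binary tree and averages the estimates at the leaves, as in the reconstruction argument of Kesten and Stigum~\cite{KS66}. Classical linearity testing then produces $K$.

\paragraph{Three Players}
For Theorem~\ref{thm:three} we write the question distribution as a mixture of games with $46$ clauses each. We then give an explicit entangled strategy whose losing probability is the probability that the small game has a parity obstruction. If $G$ is hard, many of the small games are therefore hard. There are only finitely many small games, so the result of~\cite{ZWH26} applies to them with a uniform rate.

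\subsection{Comparison to Earlier Work}
As reported in~\cite{Mit26}, Gemini showed that for $k\ge4$ the rate of classical parallel repetition must depend polynomially on the number of questions. That statement concerns the classical value of general games. Theorem~\ref{thm:four} concerns XOR games, and its single-copy bound holds against entangled players. The distinction matters: the classical bias of Mermin's game does not decay under XOR repetition~\cite{BBLV13}, but entangled players win that game with certainty.

Bannink et al.~\cite{BBBLL19} bound the repeated entangled bias of certain games on linear forms by powers of a Gowers norm of the target. Theorem~\ref{thm:three} covers all three-player games with linear questions, and its bound is in terms of the bias itself. Its proof uses a technique of Girish et al.~\cite{GHMRZ21}, who decomposed conditioned GHZ distributions into constant-size hard pieces called bow ties.

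That Cauchy--Schwarz arguments for linear forms can deteriorate with the coefficients was shown by Manners~\cite{Man18}. Using a third prover to force classical behavior is a familiar idea; see for example~\cite{IV12}.

\section{Notation \& Preliminaries}
All constants hidden by $O(\cdot)$ are absolute. Unless stated otherwise, the variables in an expectation are uniform and independent.

\subsection{XOR Games}
An entangled strategy consists of a unit vector $\psi$ in a finite-dimensional space $H_1\otimes\dots\otimes H_k$ and Hermitian unitaries $A_j(q_j)$ on $H_j$. We omit tensor products with the identity. The bias of the strategy is $\E_q(-1)^{t(q)}\ev{A_1(q_1)\cdots A_k(q_k)}$, and $\beta^*$ is the supremum over strategies. The game $G\oplus H$ draws $G$ and $H$ independently and XORs their targets.

\begin{fact}\label{fact:basic}
For XOR games $G$ and $H$:
\begin{enumerate}
\item $\beta^*(G\oplus H)\le\beta^*(G)$.
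\item $\omega^*(G^n)\le\E_{S\subseteq[n]}\beta^*(G^{\oplus|S|})$, where $\beta^*(G^{\oplus0})=1$.
\item For all unitaries $U_j(q_j)$ on $H_j$, $\ \beta^*(G)\ge\mathrm{Re}\,\E_q(-1)^{t(q)}\ev{U_1(q_1)\cdots U_k(q_k)}$.
\end{enumerate}
\end{fact}
\begin{proof}
For (1), fix the questions of $H$. For (2), expand the indicator of winning all copies in the Fourier basis. For (3), adjoin the state $(|0^k\rangle+|1^k\rangle)/\sqrt2$ and use the observables $|1\rangle\langle0|\otimes U_j+|0\rangle\langle1|\otimes U_j^*$.
\end{proof}

The next two results are needed only for Theorem~\ref{thm:three}.

\begin{theorem}[\cite{BH23}]\label{thm:bh}
If a three-player XOR game has $\beta^*=1$, then there are real-valued functions $\theta_1,\theta_2,\theta_3$ such that $\theta_1(q_1)+\theta_2(q_2)+\theta_3(q_3)\equiv t(q)\pmod2$ for every $q$ in the support.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.2]{ZWH26}}]\label{thm:zwh}
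For every three-player XOR game $G$ with $\beta^*(G)<1$, there is $r<1$ such that $\beta^*(G^{\oplus n})\le r^n$ for all $n$.
\end{theorem}

\subsection{Finite Fields and Linearity Testing}
Let $\F=\F_{2^m}$ and $\Tr(a)=\sum_{r=0}^{m-1}a^{2^r}\in\F_2$. The characters of $(\F,+)$ are the functions $b\mapsto(-1)^{\Tr(\kappa b)}$ for $\kappa\in\F$. Every additive map $\F\to\F$ has the form $a\mapsto\sum_{r=0}^{m-1}\theta_ra^{2^r}$ for unique $\theta_r\in\F$.

\begin{theorem}[\cite{BLR93}]\label{thm:blr}
If $\kappa:\F\to\F$ satisfies $\Pr[\kappa(a+a')\ne\kappa(a)+\kappa(a')]\le\delta$, then $\kappa$ agrees with an additive map on all but an $O(\delta)$ fraction of $\F$.
\end{theorem}

\subsection{The Game $G_m$}
Let $\Lambda$ contain one element from each orbit of the map $a\mapsto a^2$ on $\F\setminus\F_2$. Then $|\Lambda|\ge L$. For $\lambda\in\Lambda$, define
\[\ell_1(x,y)=x,\qquad\ell_2(x,y)=y,\qquad\ell_3(x,y)=x+y,\qquad\ell_4(x,y)=x+\lambda y.\]
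We write $\ell_j^\lambda$ when the label needs to be shown. Since $\lambda\notin\{0,1\}$, any two of these forms are linearly independent.

In $G_m$, the referee draws $\lambda\in\Lambda$ and $p=(x,y,u,w)\in\F^4$ uniformly. Player $j$ receives $\lambda$ and
\[z_j(p)=\bigl(\ell_j(x,y),\,\ell_j(u,w)\bigr)\in\F^2 .\]
The target is $t(p)=\Tr(x)\Tr(w)$. This game has linear questions, and at most $8^m$ questions per player.

\section{Hidden Variables from Three-Way Agreement}
Suppose that each of two other parties can reproduce the action of a unitary $U$ on the shared state. The following proposition says that one fixed measurement predicts every such $U$, with an error that is independent of the dimension and of the number of unitaries.

\begin{proposition}\label{prop:hv}
Let $\psi\in H_0\otimes H_1\otimes H_2$ be a unit vector in finite dimension, and let $0<\eta\le1/10$. There is a POVM $\{G_\omega\}$ on $H_1\otimes H_2$, and a complex number $X_\omega(U)$ of modulus one for each outcome $\omega$ and each unitary $U$ on $H_0$, with the following property. For all unitaries $U,V_1,V_2$ on $H_0,H_1,H_2$ respectively,
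\[\mathrm{err}(U):=\sum_\omega\bigl\|(U-X_\omega(U))\,G_\omega^{1/2}\psi\bigr\|^2\le O\Bigl(\eta+\frac{\|(U-V_1)\psi\|^2+\|(U-V_2)\psi\|^2}{\eta}\Bigr).\]
\end{proposition}

The proof is in Appendix~\ref{app:hv}. We use the proposition to turn relations between operators into relations between numbers. Draw $\omega$ with probability $\ev{G_\omega}$.

\begin{corollary}\label{cor:transfer}
For unitaries $U,U',U''$ on $H_0$ and $\zeta\in\{\pm1\}$,
\begin{align*}
\E_\omega|X_\omega(U)-\zeta X_\omega(U')|^2&\le O\bigl(\|(U-\zeta U')\psi\|^2+\mathrm{err}(U)+\mathrm{err}(U')\bigr),\\
\E_\omega|X_\omega(U)X_\omega(U')-X_\omega(U'')|^2&\le O\bigl(\|(UU'-U'')\psi\|^2+\mathrm{err}(U)+\mathrm{err}(U')+\mathrm{err}(U'')\bigr).
\end{align*}
\end{corollary}
\begin{proof}
Let $\phi_\omega=G_\omega^{1/2}\psi$. For every operator $M$ on $H_0$ we have $\sum_\omega\|M\phi_\omega\|^2=\|M\psi\|^2$. Also,
\[\|(UU'-X_\omega(U)X_\omega(U'))\phi_\omega\|\le\|(U'-X_\omega(U'))\phi_\omega\|+\|(U-X_\omega(U))\phi_\omega\|.\]
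Both bounds now follow from the triangle inequality.
\end{proof}

\section{Key Algebraic Lemmas}
The first lemma says that the players can share a cross term between two different labels.

\begin{lemma}\label{lem:cross}
For distinct $\lambda,\mu\in\Lambda$ there are functions $g_1^{\lambda\mu},\dots,g_4^{\lambda\mu}:\F^2\to\F_2$ such that for all $x,y,u,w\in\F$,
\[\Tr(x)\Tr(w)=\sum_{j=1}^4g_j^{\lambda\mu}\bigl(\ell_j^\lambda(x,y),\,\ell_j^\mu(u,w)\bigr).\]
\end{lemma}
\begin{proof}
In characteristic two, the following identity holds for every $\nu$:
\[(\lambda+\nu)\,xw=(1+\lambda)\,xu+\lambda(1+\nu)\,yw+\lambda\,(x+y)(u+w)+(x+\lambda y)(u+\nu w).\]
Fix $0\le r<m$, and apply it with $u^{2^r},w^{2^r},\mu^{2^r}$ in place of $u,w,\nu$. The $j$-th term on the right becomes a constant multiple of $\ell_j^\lambda(x,y)\cdot\ell_j^\mu(u,w)^{2^r}$. Since $\lambda$ and $\mu$ lie in different orbits, $\lambda+\mu^{2^r}\ne0$. Divide by this number, take the trace, and sum over $r$. The left side becomes $\sum_r\Tr(xw^{2^r})=\Tr(x)\Tr(w)$.
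\end{proof}

The second lemma is a robust form of the obstruction for equal labels.

\begin{lemma}\label{lem:nosol}
There is an absolute constant $\delta_0>0$ such that for every $m$, every $\lambda\in\F\setminus\{0\}$, and every $h:\F^2\to\mathbb{C}$ with $|h|\equiv1$, one of the following exceeds $\delta_0$:
\begin{align}
&\E\,|h(a,b+b')-h(a,b)h(a,b')|^2,\label{eq:h1}\\
&\E\,|h(a+a',b)-h(a,b)h(a',b)|^2,\label{eq:h2}\\
&\E\,|h(\lambda a,b)-(-1)^{\Tr(a)\Tr(b)}h(a,\lambda b)|^2.\label{eq:h3}
\end{align}
\end{lemma}
\begin{proof}
Suppose that all three are at most $\delta$. Fix $a$, let $\delta_a$ be the value of \eqref{eq:h1} conditioned on $a$, and let $\hat h_a$ be the Fourier transform of $h(a,\cdot)$. By Parseval's identity,
\[1-\delta_a/2=\mathrm{Re}\sum_\kappa|\hat h_a(\kappa)|^2\,\hat h_a(\kappa)\le\max_\kappa\mathrm{Re}\,\hat h_a(\kappa).\]
Let $\kappa(a)$ attain the maximum. Then $\E_{a,b}|h(a,b)-(-1)^{\Tr(\kappa(a)b)}|^2\le\delta$.

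Distinct characters disagree on half of $\F$. So \eqref{eq:h2} gives $\Pr[\kappa(a+a')\ne\kappa(a)+\kappa(a')]=O(\delta)$. By Theorem~\ref{thm:blr}, $\kappa$ agrees with an additive map $K$ outside an $O(\delta)$ fraction of $\F$. Now \eqref{eq:h3} shows that the $\F_2$-bilinear form
\[(a,b)\mapsto\Tr\Bigl(\bigl(K(\lambda a)+\lambda K(a)+\Tr(a)\bigr)\,b\Bigr)\]
is nonzero with probability $O(\delta)$. A nonzero bilinear form is nonzero with probability at least $1/4$. Hence, if $\delta$ is a small enough constant,
\[K(\lambda a)+\lambda K(a)=\Tr(a)\qquad\text{for all }a\in\F.\]
Write $K(a)=\sum_r\theta_ra^{2^r}$. The coefficient of $a$ on the left is $\theta_0(\lambda+\lambda)=0$, and on the right it is $1$. This is a contradiction.
\end{proof}

\section{Main Proof}
We now prove Theorem~\ref{thm:four}, starting with the repeated games. Let $R$ be the largest number of times that any label occurs among the $n$ labels $\lambda^1,\dots,\lambda^n$.

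\begin{claim}\label{claim:repeat}
$\beta(G_m^{\oplus n})\ge\E\,2^{-R}$ and $\omega^*(G_m^n)\ge\E\,4^{-R}$.
\end{claim}

We prove this in Section~\ref{sec:repeat}. Item (2) of the theorem follows because $\Pr[R>1]\le n^2/(2L)$. Item (3) follows from Jensen's inequality, because $\E[R]/n\to1/|\Lambda|\le1/L$.

It remains to bound $\beta^*(G_m)$. Consider a strategy with bias at least $1-\eps$, where $0<\eps\le1/100$. Fix a label $\lambda$ conditioned on which the bias is at least $1-\eps$. Let $A_j(z)$, for $z\in\F^2$, be the observables for this label, and let $\psi$ be the shared state.

For random vectors $\phi,\phi'$, write $\phi\approx\phi'$ if $\E\|\phi-\phi'\|^2=O(\eps)$. This relation survives a bounded number of uses of transitivity, and it survives applying the same random unitary to both sides. Put
\[W(p)=(-1)^{t(p)}A_1(z_1(p))\cdots A_4(z_4(p)).\]
Then $\E_p\|W(p)\psi-\psi\|^2\le2\eps$. By telescoping, if $p^1,\dots,p^s$ are at most four points that are each uniformly distributed, then
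\begin{equation}\label{eq:telescope}
W(p^1)\cdots W(p^s)\,\psi\approx\psi .
\end{equation}

\begin{definition}[Rectangle Operators]
For $z\in\F^2$ and $a,b\in\F$, let
\[S_j(z;a,b)=A_j(z)\,A_j(z+(a,0))\,A_j(z+(a,b))\,A_j(z+(0,b)).\]
We abbreviate $S_4$ to $S$.
\end{definition}

The next claim says that players 2 and 3 can each reproduce the rectangle operators of player 4.

\begin{claim}\label{claim:mirror}
For independent uniform $z,z'\in\F^2$ and $a,b\in\F$,
\begin{align}
S(z;\lambda a,b)\,\psi&\approx S_3(z';a,b)^*\psi,\label{eq:m1}\\
S(z;a,\lambda b)\,\psi&\approx(-1)^{\Tr(a)\Tr(b)}S_3(z';a,b)^*\psi,\label{eq:m2}\\
S(z;\lambda a,(1+\lambda)b)\,\psi&\approx S_2(z';a,b)^*\psi.\label{eq:m3}
\end{align}
\end{claim}

From this we derive relations among the operators of player 4 alone.

\begin{claim}\label{claim:relations}
For independent uniform $z,z'\in\F^2$ and $a,a',b,b'\in\F$,
\begin{align}
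S(z;a,b)\,\psi&\approx S(z';a,b)\,\psi,\label{eq:r0}\\
S(z;a,b+b')\,\psi&=S(z;a,b)\,S(z+(0,b);a,b')\,\psi,\label{eq:r1}\\
S(z;a+a',b)\,\psi&\approx S(z;a,b)\,S(z+(a,0);a',b)\,\psi,\label{eq:r2}\\
S(z;\lambda a,b)\,\psi&\approx(-1)^{\Tr(a)\Tr(b)}S(z';a,\lambda b)\,\psi.\label{eq:r3}
\end{align}
\end{claim}

The two claims are proved in Sections~\ref{sec:mirror} and~\ref{sec:relations}.

Apply Proposition~\ref{prop:hv} with $\eta=\sqrt\eps$. Take $H_0$ to be the space of player 4, $H_1$ that of player 3, and $H_2$ that of players 1 and 2 together. The pairs $(\lambda a,b)$ and $(\lambda a,(1+\lambda)b)$ are uniform in $\F^2$. So \eqref{eq:m1} and \eqref{eq:m3} give
\[\E_{z,a,b}\,\mathrm{err}\bigl(S(z;a,b)\bigr)=O(\sqrt\eps).\]

Every operator in Claim~\ref{claim:relations} has uniformly distributed arguments. By Corollary~\ref{cor:transfer}, the numbers $X_\omega(S(z;a,b))$ therefore satisfy \eqref{eq:r0}--\eqref{eq:r3} with mean squared error $O(\sqrt\eps)$. Using \eqref{eq:r0}, we may replace the base point of every term in \eqref{eq:r1}--\eqref{eq:r3} by a single independent uniform point $z^*$. By averaging, there is a choice of $\omega$ and $z^*$ for which the function
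\[h(a,b)=X_\omega\bigl(S(z^*;a,b)\bigr)\]
makes each of \eqref{eq:h1}--\eqref{eq:h3} at most $O(\sqrt\eps)$. By Lemma~\ref{lem:nosol}, $\eps$ is at least a positive absolute constant. This proves item (1), and with it Theorem~\ref{thm:four}.

\subsection{Proof of Claim~\ref{claim:repeat}}\label{sec:repeat}
Condition on the labels, which every player sees. By a fixed rule, partition $[n]$ into $R$ blocks so that the labels within each block are distinct. For $I\subseteq[n]$, player $j$ can compute the bit
\[f_{j,I}=\sum_{\text{blocks }B}\ \sum_{\substack{i,i'\in I\cap B\\ i\ne i'}}g_j^{\lambda^i\lambda^{i'}}\Bigl(\ell_j^{\lambda^i}(x^i,y^i),\ \ell_j^{\lambda^{i'}}(u^{i'},w^{i'})\Bigr).\]
Let $t^i$ be the target of copy $i$. By Lemma~\ref{lem:cross},
\[e_I:=\sum_jf_{j,I}+\sum_{i\in I}t^i=\sum_B\Bigl(\sum_{i\in I\cap B}\Tr\,x^i\Bigr)\Bigl(\sum_{i\in I\cap B}\Tr\,w^i\Bigr).\]
Each block that meets $I$ contributes a product of two uniform bits, and all these bits are independent. Hence $\E(-1)^{e_I}\ge2^{-R}$. Taking $I=[n]$ gives the first bound.

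For the second bound we use Fourier sampling~\cite{BV97}. The players share the state $2^{-n/2}\sum_I|I\rangle^{\otimes4}$. Player $j$ applies the phase $(-1)^{f_{j,I}}$ to $|I\rangle$, applies a Hadamard gate to each qubit, and measures to obtain $\alpha_j\in\F_2^n$.

The amplitude of an outcome is $2^{-5n/2}\sum_I(-1)^{\sum_jf_{j,I}+\sum_{i\in I}\sum_j\alpha_j^i}$. There are $2^{3n}$ outcomes with $\sum_j\alpha_j=(t^1,\dots,t^n)$. So the players win all copies with probability $\bigl(\E_I(-1)^{e_I}\bigr)^2$. By convexity, the average of this over the questions is at least $4^{-R}$. \qed

\subsection{Proof of Claim~\ref{claim:mirror}}\label{sec:mirror}
The kernels of $\ell_1,\ell_2,\ell_3$ are spanned by $v_1=(0,1)$, $v_2=(1,0)$ and $v_3=(1,1)$. For distinct $l,l'\in\{1,2,3\}$, let $d=(av_l,0,0)$ and $d'=(0,0,bv_{l'})$, both in $\F^4$. Then
\[W(p)\,W(p+d)\,W(p+d+d')\,W(p+d')=\sigma\prod_{j=1}^4S_j\bigl(z_j(p);\,a\,\ell_j(v_l),\,b\,\ell_j(v_{l'})\bigr),\]
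where $\sigma=(-1)^{\Tr(a\,\ell_1(v_l))\,\Tr(b\,\ell_2(v_{l'}))}$. Since $A_j(z)^2=I$, we have $S_j(z;0,b)=S_j(z;a,0)=I$. So the factors of players $l$ and $l'$ disappear. Three choices of $(l,l')$ give the following products, where $z_j=z_j(p)$.
\[\begin{array}{c|l}
(l,l')&\text{product}\\\hline
(1,2)&S_3(z_3;a,b)\,S(z_4;\lambda a,b)\\
(2,1)&(-1)^{\Tr(a)\Tr(b)}\,S_3(z_3;a,b)\,S(z_4;a,\lambda b)\\
(1,3)&S_2(z_2;a,b)\,S(z_4;\lambda a,(1+\lambda)b)
\end{array}\]
By \eqref{eq:telescope}, each product maps $\psi$ to a vector $\approx\psi$. For uniform $p$, any two of the questions $z_j(p)$ are independent and uniform. The claim follows. \qed

\subsection{Proof of Claim~\ref{claim:relations}}\label{sec:relations}
The right side of \eqref{eq:m1} does not depend on $z$, which gives \eqref{eq:r0}. Comparing \eqref{eq:m1} with \eqref{eq:m2} gives \eqref{eq:r3}. Equation \eqref{eq:r1} is an operator identity, since the four middle factors of the product cancel.

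For \eqref{eq:r2}, let
\[P=A_4(z)\,A_4(z+(a,0)),\qquad Y=A_4(z+(a,b))\,A_4(z+(0,b)),\qquad T=S(z+(a,0);a',b).\]
Expanding the definitions gives $S(z;a,b)=PY$ and $S(z;a+a',b)=PTY$. It therefore suffices to show that $TY\psi\approx YT\psi$.

Choose $p$ uniformly subject to $z_4(p)=z+(0,b)$, and let $d=\bigl(\frac{a}{1+\lambda}v_3,0,0\bigr)$. In the product $W(p+d)W(p)$, the factor of player 3 is the identity and the factor of player 4 is $Y$. By \eqref{eq:telescope}, $Y\psi\approx Y'\psi$ for a random unitary $Y'$ acting on players 1 and 2. By \eqref{eq:m1}, $T\psi\approx T'\psi$ for a random unitary $T'$ acting on player 3. Operators of different players commute, so
\[TY\psi\approx TY'\psi=Y'T\psi\approx Y'T'\psi=T'Y'\psi\approx T'Y\psi=YT'\psi\approx YT\psi.\eqno\qed\]

\subsection{Proof of Corollary~\ref{cor:flat}}
Let $M=\lceil1/\eta\rceil$, and choose $m$ so that $\beta^*(G_m^{\oplus n^M})\ge1/3$. By Fact~\ref{fact:basic}(1), the numbers $b_s=\beta^*(G_m^{\oplus n^s})$ for $0\le s\le M$ are non-increasing and lie in $[1/3,1-\eps_0]$. So $b_s-b_{s+1}\le\eta$ for some $s<M$. Take $H=G_m^{\oplus n^s}$. \qed

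\section{Three Players}
We now prove Theorem~\ref{thm:three}. A \emph{gadget} is a label $\lambda$ together with a list of points $q^1,\dots,q^{46}\in Q_\lambda$ and signs $\sigma_1,\dots,\sigma_{46}\in\{\pm1\}$ such that
\begin{equation}\label{eq:cycle}
\sum_s\sigma_s\,\theta(q^s_j)=0\qquad\text{for each player $j$ and every real-valued function }\theta .
\end{equation}
The gadget is \emph{odd} if $\sum_s\sigma_s\,t(\lambda,q^s)$ is odd. For a gadget $\Gamma$, let $G_\Gamma$ be the XOR game that asks a uniformly random point of the list. If $\Gamma$ is odd, then $\beta^*(G_\Gamma)<1$ by \eqref{eq:cycle} and Theorem~\ref{thm:bh}.

\begin{claim}\label{claim:gadget}
For every three-player XOR game $G$ with linear questions, there is a random gadget $\Gamma$ such that each $(\lambda,q^s)$ has the question distribution of $G$, and $\beta^*(G)\ge1-2\Pr[\Gamma\text{ is odd}]$.
\end{claim}

We prove this in Section~\ref{sec:gadget}. It gives $\delta:=\Pr[\Gamma\text{ is odd}]\ge\eps/2$.

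Up to renaming questions, there are at most $D$ games of the form $G_\Gamma$, where $D$ is an absolute constant. By Theorem~\ref{thm:zwh}, a single absolute constant $r\in(0,1)$ works for all of them that have bias below $1$.

The referee of $G^{\oplus n}$ may first draw independent gadgets $\Gamma_1,\dots,\Gamma_n$ and then ask a random point of each. Suppose that $N$ of these gadgets are odd. Then at least $N/D$ of the odd gadgets define the same game, so Fact~\ref{fact:basic}(1) gives $\beta^*(\bigoplus_iG_{\Gamma_i})\le r^{N/D}$. Averaging over the gadgets,
\[\beta^*(G^{\oplus n})\le\E\,r^{N/D}=\bigl(1-\delta(1-r^{1/D})\bigr)^n\le(1-c\eps)^n,\qquad c=\frac{1-r^{1/D}}2.\]
The bound on $\omega^*(G^n)$ follows from Fact~\ref{fact:basic}(2). This proves Theorem~\ref{thm:three}.

\subsection{Proof of Claim~\ref{claim:gadget}}\label{sec:gadget}
We work conditioned on the label, and write $Q=Q_\lambda$. Below, $(j,l,l')$ ranges over the three cyclic shifts of $(1,2,3)$. Let
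\[K_j=\{q\in Q:q_j=0\},\qquad Q'=K_1+K_2+K_3,\qquad Q_0=\bigcap_j\,(K_l+K_{l'}).\]

\paragraph{Local Data}
Every player can tell which coset of $Q'$ contains the question $q$. Using shared randomness, they agree on a uniform point $o$ of that coset. Then $o\in Q$ and $d=q-o\in Q'$ are independent and uniform, and player $j$ knows $d_j$. For $e\in Q'$, put $F(e)=t(\lambda,o+e)$, viewed as an integer.

For each coset of $K_l+K_{l'}$ in $Q'$, fix a representative in $K_j$. Let $s^j\in K_j$ be the representative of the coset containing $d$. Players $l$ and $l'$ both know $s^j$. The element
\[\rho=d-s^1-s^2-s^3\]
lies in $Q_0$, and player $j$ knows $\rho_j$.

Every $e\in Q_0$ lies in both $K_j+K_l$ and $K_j+K_{l'}$. So we can fix $a^j(e)\in K_l$ and $b^j(e)\in K_{l'}$ that depend only on $e_j$ and have $j$-th coordinate $e_j$.

\paragraph{The Gadget}
Let $\rho'\in Q_0$ be uniform and independent of $(o,d)$. Write $[e,e']=F(e+e')-F(e)-F(e')+F(0)$, and define
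\begin{align*}
h_j&=[s^l+a^j(\rho),\,s^{l'}]+[s^l,\,b^j(\rho)]+F(s^l)-F(0)-[a^j(\rho),\,b^j(\rho')],\\
Z&=F(d)-F(0)+F(\rho')-F(\rho+\rho')-h_1-h_2-h_3 .
\end{align*}
Given $o$, the number $h_j$ depends only on $d_j$ and $\rho'_j$. The expression $Z$ is a signed sum of $4+3\cdot14=46$ values of $t$. Its points and signs form our gadget, which is odd exactly when $Z$ is odd. Each point has the form $o+e$ with $e$ independent of $o$, so each point is uniform in $Q$.

To verify \eqref{eq:cycle}, we show that $Z=0$ whenever $F$ is replaced by $f_1+f_2+f_3$, where $f_j(e)$ depends only on $e_j$. Constants cancel in $Z$, so we may assume $f_j(0)=0$. For $e\in K_l$ and $e'\in K_{l'}$ we then have $[e,e']=f_j(e+e')-f_j(e)-f_j(e')$. Hence
\begin{align*}
[s^l+a^j(\rho),\,s^{l'}]&=f_j(d)-f_j(s^l+\rho)-f_j(s^{l'}),\\
[s^l,\,b^j(\rho)]&=f_j(s^l+\rho)-f_j(s^l)-f_j(\rho),\\
[a^j(\rho),\,b^j(\rho')]&=f_j(\rho+\rho')-f_j(\rho)-f_j(\rho').
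\end{align*}
Also $\sum_jF(s^l)=\sum_j\bigl(f_j(s^l)+f_j(s^{l'})\bigr)$, because $f_j(s^j)=0$. Summing over $j$ gives $h_1+h_2+h_3=F(d)+F(\rho')-F(\rho+\rho')$, so $Z=0$.

\paragraph{The Strategy}
For each label and each point $o$, the players share the state
\[\Psi=|Q_0|^{-1/2}\sum_{\rho'\in Q_0}(-1)^{F(\rho')}\,|\rho'_1\rangle|\rho'_2\rangle|\rho'_3\rangle .\]
Player $j$ uses the unitary $U_j:|\rho'_j\rangle\mapsto(-1)^{h_j}|\rho'_j+\rho_j\rangle$, and player 1 includes the additional sign $(-1)^{F(0)}$. Since $t(\lambda,q)=F(d)$,
\[(-1)^{t(\lambda,q)}\,\langle\Psi|U_1U_2U_3|\Psi\rangle=\E_{\rho'}(-1)^Z .\]
By Fact~\ref{fact:basic}(3), $\beta^*(G)\ge\E(-1)^Z=1-2\Pr[\Gamma\text{ is odd}]$. \qed

\appendix
\section{Proof of Proposition~\ref{prop:hv}}\label{app:hv}
We first restrict each $H_j$ to the support of the reduced state $\rho_j$ of $\psi$, so that $\rho_j$ is invertible. On operators on $H_j$ we use the inner product
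\[\ip{M}{M'}=\tr\bigl(\rho_j^{1/2}M^*\rho_j^{1/2}M'\bigr).\]
We write $\|M\|_\rho$ for the corresponding norm. It is at most the operator norm.

\paragraph{Transfer Maps}
For an operator $N$ on the two spaces other than $H_j$, let
\[T_j(N)=\rho_j^{-1/2}\,\tr_{\ne j}\bigl(N|\psi\rangle\langle\psi|\bigr)\,\rho_j^{-1/2},\qquad\text{so that}\qquad\ev{M^*N}=\ip{M}{T_j(N)}.\]
This is the transpose map associated with $\psi$ (compare~\cite{Pet86}). It is linear, positive and unital, so it sends POVMs to POVMs. It also preserves expectations in $\psi$. By the Schmidt decomposition, $T_0$ is onto.

Let $T_{ji}$ be the restriction of $T_j$ to operators on $H_i$. The identity above shows that $T_{ij}$ is the adjoint of $T_{ji}$, so $T_{ji}T_{ij}$ is self-adjoint with nonnegative spectrum. It is also a positive unital map, so its powers are bounded and its spectrum lies in $[0,1]$. Hence each $T_{ji}$ is a contraction for $\|\cdot\|_\rho$. Consequently, for $M$ and $N$ on two different spaces,
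\begin{equation}\label{eq:cs}
|\ev{M^*N}|\le\|M\|_\rho\,\|N\|_\rho .
\end{equation}

Let $\Phi=\frac12(T_{01}T_{10}+T_{02}T_{20})$. Let $\Pi$ be the spectral projection of $\Phi$ for the interval $[1-\eta,1]$, and let $\Theta$ be the inverse of $\Phi$ on the range of $\Pi$, extended by zero. Then $\Phi\Theta=\Pi$, $\ \Pi\Theta=\Theta$, and $\|\Theta\|\le1/(1-\eta)$.

\paragraph{Estimators}
A \emph{$C$-estimator} is a POVM $\{G_\omega\}$ on $H_1\otimes H_2$, together with linear functionals $\xi_\omega$, such that for every operator $M$ on $H_0$,
\[\sum_\omega\xi_\omega(M)\,T_0(G_\omega)=\Pi M\qquad\text{and}\qquad\sum_\omega|\xi_\omega(M)|^2\,\ev{G_\omega}\le C\|M\|_\rho^2 .\]
A $C$-estimator exists for some finite $C$. Indeed, take any POVM whose elements span all operators on $H_1\otimes H_2$, and use that $T_0$ is onto.

Given a $C$-estimator, put $E_\omega=T_0(G_\omega)$ and define
\[G'_{\omega\omega'}=T_{10}(E_\omega)\otimes T_{20}(E_{\omega'}),\qquad\xi'_{\omega\omega'}(M)=\tfrac12\bigl(\xi_\omega(\Theta M)+\xi_{\omega'}(\Theta M)\bigr).\]
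Then $G'$ is a POVM, and
\[\sum_{\omega,\omega'}\xi'_{\omega\omega'}(M)\,G'_{\omega\omega'}=\tfrac12\bigl(T_{10}(\Theta M)+T_{20}(\Theta M)\bigr).\]
The map $T_0$ sends this to $\Phi\Theta M=\Pi M$, which is the first requirement.

Under $G'$, each of $\omega$ and $\omega'$ has the same distribution that $\omega$ has under $G$. By \eqref{eq:cs}, the second moment of $\xi'(M)$ is therefore at most
\[\frac C2\|\Theta M\|_\rho^2+\frac12\bigl|\ev{T_{10}(\Theta M)^*\,T_{20}(\Theta M)}\bigr|\le\frac{C+1}{2(1-\eta)^2}\,\|M\|_\rho^2 .\]
So we obtain a $C'$-estimator with $C'=(C+1)/(2(1-\eta)^2)$. For $\eta\le1/10$, the map $C\mapsto C'$ is a contraction whose fixed point is $1/(2(1-\eta)^2-1)\le1+7\eta$. After finitely many iterations we reach a $(1+8\eta)$-estimator $(G_\omega,\xi_\omega)$. We extend this POVM arbitrarily to the original spaces.

\paragraph{The Error Bound}
Let $U,V_1,V_2$ be unitaries on the original spaces, and let $M,N_1,N_2$ be their compressions to the supports. These compressions have $\|\cdot\|_\rho$-norm at most $1$. Put $\gamma_i=\frac12\|(U-V_i)\psi\|^2$ and $\gamma=\gamma_1+\gamma_2$. Then
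\[\|T_{i0}M\|_\rho\ge\mathrm{Re}\,\ev{N_i^*M}=1-\gamma_i,\]
so $\|T_{i0}M\|_\rho^2\ge1-2\gamma_i$ and $\ip{M}{\Phi M}\ge1-\gamma$.

Since $\Phi\le I-\eta(I-\Pi)$, we get $\ip{M}{(I-\Pi)M}\le\gamma/\eta$. It follows that $\ip{M}{\Pi M}\ge1-2\gamma/\eta$. Therefore
\[\sum_\omega\bigl\|(U-\xi_\omega(M))\,G_\omega^{1/2}\psi\bigr\|^2=1+\sum_\omega|\xi_\omega(M)|^2\,\ev{G_\omega}-2\ip{M}{\Pi M}\le8\eta+\frac{4\gamma}\eta .\]

Finally, let $X_\omega(U)$ be a point of the unit circle nearest to $\xi_\omega(M)$. Since $U$ is unitary, $\bigl||\xi_\omega(M)|-1\bigr|\cdot\|\phi\|\le\|(U-\xi_\omega(M))\phi\|$ for every vector $\phi$. So replacing $\xi_\omega(M)$ by $X_\omega(U)$ multiplies the sum by at most $4$. \qed

\end{document}
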